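\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Ag}{\mathcal{A}}
\newcommand{\Kg}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\am}{{a_{\max}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\opn}[1]{|\!|\!|#1|\!|\!|}

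\title{Dispersive estimates for $N$-body Schr\"odinger operators
with bound subsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $H=-\Delta+V$ be the Hamiltonian of $N\geq2$ particles in $\R^n$, $n\geq3$,
with masses $m_j$ and with the center of mass removed. It acts in $L^2(X)$, where
$X=\{x\in\R^{nN}:\sum m_jx_j=0\}$ carries the norm $|x|^2=\sum2m_j|x_j|^2$ and has
dimension $d=n(N-1)$. We write $\Ag$ for the lattice of decompositions of
$\{1,\dots,N\}$ into clusters, $a\leq b$ meaning that $a$ refines $b$. Its least
and greatest elements are $0$ and $\am$. For $a\in\Ag$, $X_a$ is the subspace on
which the particles of each cluster coincide and $X^a=X_a^\perp$. Thus $x=x^a+x_a$
and $X^a+X^b=X^{a\vee b}$. A set $\Gamma$ of at least two particles is identified
with the decomposition whose only nontrivial cluster is $\Gamma$. We assume that
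\begin{equation}\label{pot}
V(x)=\sum_\Gamma V_\Gamma(x^\Gamma),\qquad
V_\Gamma\in\Sg(X^\Gamma)\ \text{is real valued}.
\end{equation}
Pair interactions are the case in which $V_\Gamma=0$ for $|\Gamma|>2$. There is no
condition on the size or the sign of $V_\Gamma$.

The subsystem Hamiltonians $H^a$ in $L^2(X^a)$ are defined by
\[
H_a=-\Delta+\sum_{\Gamma\leq a}V_\Gamma=H^a\otimes1+1\otimes(-\Delta_{X_a}).
\]
We denote by $P_a$ the orthogonal projection onto the point spectral subspace of
$H^a$, and also its tensor product with the identity of $L^2(X_a)$. By convention
$H^0=0$ and $P_0=1$. The projection onto the absolutely continuous subspace of $H$
is $P_{\rm ac}=1-P_\am$. The \emph{thresholds} of $H^\Gamma$ are the eigenvalues of
the operators $H^b$, $b<\Gamma$.

\begin{definition}
$H$ is of generic type if, for every $\Gamma$, every threshold $\mu$ of $H^\Gamma$
and every $f\in\Sg(X^\Gamma)$,
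\begin{equation}\label{gen}
\sup_{\eta>0}|\la f,(H^\Gamma-\mu-i\eta)^{-1}f\ra|<\infty .
\end{equation}
\end{definition}

This says that no threshold is an eigenvalue or a resonance (cf. \cite{JK},
\cite{BC}). Bound states of subsystems are allowed, and so are embedded
eigenvalues. We set
\[
\nu=\min\{\dim X_a:\ a\neq\am,\ P_a\neq0\}.
\]
Thus $\nu=n(k-1)$, where $k\geq2$ is the least number of fragments, each a bound
cluster or a single particle, into which the system can be divided. Our main
result gives the exact rate of dispersion.

\begin{theorem}\label{main}
Let $V$ satisfy \eqref{pot} and let $H$ be of generic type. Then $P_\am$ has finite
rank. Let $\theta(t)=|t|^{-d}+|t|^{-\nu}$. There is a constant $C$ such that, for
$2\leq p\leq\infty$, $1/p+1/q=1$ and $t\neq0$,
\begin{equation}\label{disp}
C^{-1}\theta(t)^{\frac12-\frac1p}\leq
\|e^{-itH}P_{\rm ac}\|_{L^q\to L^p}\leq C\,\theta(t)^{\frac12-\frac1p}.
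\end{equation}
\end{theorem}

For instance, if three particles in $\R^3$ form a system of generic type and some
pair has a bound state, the $L^1$-$L^\infty$ norm is comparable to $|t|^{-3}$ for
$|t|\leq1$ and to $|t|^{-3/2}$ for $|t|\geq1$. The next proposition explains the
word generic.

\begin{proposition}\label{typical}
Let $w(y)=\exp(-\la y\ra^{1/2})$, where $\la y\ra=(1+|y|^2)^{1/2}$.

\noindent{\rm(1)} If $H^\Gamma$ is of generic type for all $\Gamma\neq\am$, then
$H+gw(x)$ is of generic type for almost every $g\in\R$.

\noindent{\rm(2)} Let $N=3$, let $H^{\{1,2\}}$ and $H^{\{1,3\}}$ be of generic type
and let $V_{\{2,3\}}=gw$. Then $H$ is of generic type for almost every $g>0$.
\end{proposition}

\begin{remark}
Applying (1) to clusters of increasing size, we see that every system \eqref{pot}
becomes of generic type after an arbitrarily small change of the $V_\Gamma$.
Statement (2) gives examples with large pair interactions only and with two binding
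pairs.
\end{remark}

\begin{remark}
Suppose that $H^\Gamma$ has finitely many eigenvalues, none of them a threshold,
and that it satisfies the upper bound of \eqref{disp}. Then
$\la f,e^{-itH^\Gamma}P_{\rm ac}f\ra$ is integrable in $t$ and \eqref{gen} follows
by the Laplace transform. Hence, among systems without eigenvalues at thresholds,
being of generic type is equivalent to the conclusion of Theorem \ref{main} for all
the $H^\Gamma$. We do not treat singular thresholds, slowly decaying potentials or
$n\leq2$.
\end{remark}

\begin{remark}
For $N=2$ the theorem goes back to Journ\'e, Soffer and Sogge \cite{JSS}. It also
follows from the $L^p$ boundedness of wave operators (\cite{Y}, \cite{FY}; see
\cite{CMY} for recent work), and much larger classes of potentials are known to be
admissible (\cite{BG}). The estimate is also known for charge transfer models, in
which several two-body potentials move along prescribed straight lines
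(\cite{RSS}).
\end{remark}

\begin{remark}
For $N\geq3$, asymptotic completeness (\cite{SS}; see \cite{HS}) gives no rate of
decay. The method of \cite{JMP} gives decay in weighted $L^2$ spaces for energies
away from thresholds, and the resolvent near two-cluster thresholds is studied in
\cite{SW}. Global smoothing and Strichartz estimates were obtained in \cite{IO} and
\cite{Ho} for small potentials, which have no bound states; the removal of the
smallness assumption is raised as a problem in \cite{Z}. To our knowledge, no
global $L^1$-$L^\infty$ estimate has been proved for an interacting $N$-body system
with bound subsystems.
\end{remark}

Our method has some resemblance to the way in which Finco and Yajima \cite{FY} handle a singular
two-body resolvent. They invert $1+(-\Delta-z)^{-1}V$ up to a finite dimensional
block and split off the pole which carries the eigenprojection. The remainder is
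treated as in the regular case, and the finite rank terms are reduced to harmonic
analysis on the line. We work in the time variable and treat each
subsystem in turn. There are two obstacles. The potential does not decay along the
subspaces $X_\Gamma$, so that the perturbation is not compact. Moreover, the pole
due to a bound subsystem has infinite rank in $L^2(X)$, and the kinetic energy of
the other particles spreads it over a half line. We overcome the first by a norm
$\|\cdot\|_\flat$, weaker than the $L^1$ norm, in which every collision is
integrable in time. We overcome the second by making the bound components into new
unknowns. The outcome is the formula
\begin{equation}\label{rep}
e^{-itH}=\sum_{a\in\Ag}\Big(U_a(t)\Lambda_a+\int_0^tU_a(t-s)M_a(s)\,ds\Big),
\qquad U_a(t)=e^{-itH_a}P_a,
\end{equation}
for $t\geq0$, in which $\Lambda_a$ is bounded and $M_a(s)$ is integrable over
$(0,\infty)$ with respect to the operator norm associated with $\|\cdot\|_\flat$.

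Several ingredients are borrowed. Writing a potential as an integral of phase
space translations comes from \cite{JSS}, and the use of Wiener's theorem for
dispersive estimates from \cite{Be} and \cite{BG}. The cluster expansion is that of
Weinberg and van Winter (\cite{We}, \cite{vW}). That high iterates of a connected
kernel are better behaved is an idea of Faddeev \cite{Fa}. Equations on the direct
sum of the channel spaces occur in \cite{CG}. The proof of Proposition
\ref{typical} uses fractional moments as in \cite{AM}.

Section 2 recalls some spectral theory and introduces the norms. In Section 3 we
replace $H$ by a system with one unknown for each $a\in\Ag$. In Section 4 we study
the Born series of this system and sum it up to a term of finite rank. That term is
the subject of Section 5, where \eqref{gen} enters and \eqref{rep} is proved.
Theorem \ref{main} and Proposition \ref{typical} are deduced in Section 6.

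The inner product is antilinear in its first argument, and $|h\ra\la h'|$ is the
operator $f\mapsto\la h',f\ra h$. We write $\pi_a$ and $\pi^a$ for the orthogonal
projections onto $X_a$ and $X^a$, $D=-i\nabla$, $U(t)=e^{it\Delta}$ and
$\C^+=\{\operatorname{Im}z>0\}$. Transposes are taken with respect to
$\int uf\,dx$. Integrals of operators are strong integrals in $L^2$.

\section{Preliminaries}

\subsection{Spectral theory}

The following facts are known for all potentials \eqref{pot}; see \cite{PSS},
\cite{FH}, \cite{AHS} and the survey \cite{HS}.

\begin{lemma}\label{known}
{\rm(1)} $H$ has no positive eigenvalues and no singular continuous spectrum.
Eigenvalues which are not thresholds have finite multiplicity and can accumulate
only at thresholds.

\noindent{\rm(2)} The eigenfunctions $\psi$ for such eigenvalues satisfy
$e^{\varepsilon|x|}\psi\in L^2$ for some $\varepsilon>0$. Hence they belong to
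$\Sg(X)$, by elliptic regularity.

\noindent{\rm(3)} Let $\lambda\in\R$ not be a threshold and let $P_{\{\lambda\}}$
be the orthogonal projection onto $\ker(H-\lambda)$. Then
$\la x\ra^{-1}(H-\lambda-i\eta)^{-1}(1-P_{\{\lambda\}})\la x\ra^{-1}$ is bounded in
$L^2$ uniformly for $0<\eta<1$.
\end{lemma}

When $\lambda$ is an eigenvalue, (3) is the limiting absorption principle for
$H+P_{\{\lambda\}}$ (\cite{AHS}).

\subsection{Free propagator}

For a real symmetric operator $A\geq0$ on $X$ and for $w=(\xi,y)\in X\times X$ we put
\[
E(A)=e^{-iD\cdot AD},\qquad \rho(w)=e^{i(\xi\cdot x+y\cdot D)}.
\]
Then $U(t)=E(t)$, and $\rho(w)$ is a translation followed by multiplication by a
function of modulus one. With a real bilinear form $\sigma$,
\begin{equation}\label{weyl}
\rho(w)\rho(w')=e^{i\sigma(w,w')}\rho(w+w'),\qquad
E(A)\rho(\xi,y)=\rho(\xi,y-2A\xi)E(A).
\end{equation}
We define two norms on $L^2(X)$, with values in $[0,\infty]$:
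\[
\|u\|_\sharp=\sup_{A\geq0}\|E(A)u\|_\infty,\qquad
\|f\|_\flat=\sup\Big\{\Big|\int uf\,dx\Big|:\ u\in L^2,\ \|u\|_\sharp\leq1\Big\}.
\]
Each is a supremum of moduli of continuous linear functionals on $L^2$. Hence each
is lower semicontinuous and obeys Minkowski's inequality for integrals and series
convergent in $L^2$. With $\hat u(k)=\int e^{-ik\cdot x}u\,dx$ we have
\begin{equation}\label{compare}
\|u\|_\infty\leq\|u\|_\sharp\leq(2\pi)^{-d}\|\hat u\|_1,\qquad
\|f\|_\flat\leq\|f\|_1 .
\end{equation}
For a bounded operator $T$ in $L^2$, $\opn T$ is the least constant such that
$\|Tf\|_\flat\leq\opn T\|f\|_\flat$ whenever $\|f\|_\flat<\infty$.

\begin{lemma}\label{free}
{\rm(1)} $\rho(w)$ and $E(A)$ increase neither of the two norms.

\noindent{\rm(2)} If $A>0$, then
$\|E(A)f\|_\sharp\leq\det(4\pi A)^{-1/2}\|f\|_\flat$.

\noindent{\rm(3)} Let $\pi_Z$ be the orthogonal projection onto a subspace $Z$ of
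$X$ and let $W\in\Sg(Z)$. If $A_Z=\pi_ZA|_Z$ is positive definite, then
\[
\opn{W(\pi_Zx)E(A)}\leq\det(4\pi A_Z)^{-1/2}\|W\|_{L^1(Z)} .
\]
\end{lemma}

\begin{proof}
(1) For $\|\cdot\|_\sharp$ this follows from \eqref{weyl} and
$E(A')E(A)=E(A'+A)$. For $\|\cdot\|_\flat$ it follows by duality, since $E(A)$ is
its own transpose and the transpose of $\rho(\xi,y)$ is $\rho(\xi,-y)$.

(2) The convolution kernel of $E(A)$ has modulus $\det(4\pi A)^{-1/2}$, which
decreases as $A$ increases. Hence
$\|E(A+A')u\|_\sharp\leq\det(4\pi A)^{-1/2}\|u\|_1$ for $A'\geq0$ and
$u\in L^1\cap L^2$. Pairing with $f$ gives the required bound for
$\|E(A+A')f\|_\infty$.

(3) By duality and the same monotonicity, it suffices to show that
\begin{equation}\label{dual}
\|E(A)Wu\|_\infty\leq\det(4\pi A_Z)^{-1/2}\|W\|_1\|u\|_\sharp
\end{equation}
for all $A\geq0$ with $A_Z>0$. The Schwartz functions
$u_j=e^{-|x|^2/j}e^{\Delta/j}u$ converge to $u$ in $L^2$, and
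$\|u_j\|_\sharp\leq\|u\|_\sharp$ because both factors are averages of the $\rho(w)$
against probability measures. So we may assume that $u\in\Sg$. Write
$W(z)=\int_Ze^{i\xi\cdot z}\tilde W(\xi)d\xi$. Then
\[
E(A)Wu(x)=\frac1{(2\pi)^d}\int e^{ik\cdot x-ik\cdot Ak}\hat u(k)
\Big(\int_Z\tilde W(\xi)e^{i\xi\cdot\zeta-i\xi\cdot A_Z\xi}d\xi\Big)dk,
\]
where $\zeta=\pi_Z(x-2Ak)$. The inner integral is equal to
\[
\gamma\int_ZW(z)e^{i(\zeta-z)\cdot A_Z^{-1}(\zeta-z)/4}dz,\qquad
|\gamma|=\det(4\pi A_Z)^{-1/2}.
\]
Expanding the exponent in $k$ and integrating in $k$ first, we obtain
\[
E(A)Wu(x)=\gamma\int_ZW(z)e^{i\phi(x,z)}
\big(E(\tilde A)u\big)\big(x-AA_Z^{-1}(\pi_Zx-z)\big)dz,
\]
with $\phi$ real and $\tilde A=A-AA_Z^{-1}\pi_ZA$. Since
$A^{1/2}A_Z^{-1}\pi_ZA^{1/2}$ is an orthogonal projection, $\tilde A\geq0$. This
proves \eqref{dual}.
\end{proof}

\subsection{Channel propagators}

For a subspace $\Sigma\subset X\times X$ and $\varphi\in L^1(\Sigma)$, let
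$\Op_\Sigma(\varphi)=\int_\Sigma\varphi(w)\rho(w)dw$. Its operator norm with respect
to each of $\|\cdot\|_2$, $\|\cdot\|_\flat$ and $\|\cdot\|_\sharp$ is at most
$\|\varphi\|_1$. By \eqref{weyl},
\begin{equation}\label{prod}
\Op_{\Sigma_1}(\varphi_1)\Op_{\Sigma_2}(\varphi_2)=\Op_{\Sigma_1+\Sigma_2}(\varphi),
\qquad\|\varphi\|_1\leq\|\varphi_1\|_1\|\varphi_2\|_1 .
\end{equation}
Indeed, $\varphi$ is the integral of
$e^{i\sigma(w_1,w_2)}\varphi_1(w_1)\varphi_2(w_2)$ over the fibers of the map
$(w_1,w_2)\mapsto w_1+w_2$. It is a Schwartz function if $\varphi_1$ and
$\varphi_2$ are. We say that $\Sigma$ is of \emph{type} $a$ if
\[
X^a\times\{0\}\subset\Sigma\subset X^a\times X^a .
\]
The sum of subspaces of types $a$ and $b$ is of type $a\vee b$.

The potential $V_\Gamma$ has the form $\Op_\Sigma(\varphi)$ with
$\Sigma=X^\Gamma\times\{0\}$ and $\varphi\in\Sg$. If $h,h'\in\Sg(X^a)$, then
$|h\ra\la h'|\otimes1$ has this form with $\Sigma=X^a\times X^a$ and
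$\varphi(w)=(2\pi)^{-\dim X^a}\la h',\rho(-w)h\ra$. This $\varphi$ is a Schwartz
function which depends continuously on $h$ and $h'$. When $h$ and $h'$ run over the
Hermite functions, these $\varphi$ span a dense subspace of $\Sg(\Sigma)$, hence of
$L^1(\Sigma)$.

\begin{lemma}\label{channel}
Let $P_b=\sum_j|\psi_j\ra\la\psi_j|\otimes1$, where the $\psi_j\in\Sg(X^b)$ are
finitely many orthonormal eigenfunctions of $H^b$, and let
$U_b(t)=e^{-itH_b}P_b$. Then, for $t>0$,
\begin{equation}\label{Ub}
\opn{U_b(t)}\leq C,\qquad
\|U_b(t)f\|_\sharp\leq Ct^{-\frac12\dim X_b}\|f\|_\flat .
\end{equation}
If $B=\Op_\Sigma(\varphi)$, where $\varphi\in\Sg(\Sigma)$ and $\Sigma$ is of type
$e\not\leq b$, then
\begin{equation}\label{BU}
\opn{BU_b(t)}\leq C\la t\ra^{-n/2}.
\end{equation}
\end{lemma}

\begin{proof}
With $\lambda_j$ the eigenvalues and $\psi_j'=e^{i\Delta}\psi_j$, we have
\[
U_b(t)=\sum_je^{-it\lambda_j}E(t\pi_b)\big(|\psi_j\ra\la\psi_j|\otimes1\big)
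=\sum_je^{-it\lambda_j}\big(|\psi_j\ra\la\psi_j'|\otimes1\big)E(t\pi_b+\pi^b).
\]
By Lemma \ref{free}, the first expression gives the first bound in \eqref{Ub} and
the second expression gives the second.

As $e\not\leq b$, there is a pair $\alpha\leq e$ whose two particles lie in
different clusters of $b$. Then $Z=X^\alpha$ has dimension $n$ and meets $X^b$ only
at $0$, so that $\pi_Z\pi_b|_Z>0$. Write $\Sigma=(Z\times\{0\})\oplus\Sigma'$ and
integrate over the first summand. This gives
$B=\int_{\Sigma'}\rho(w')W_{w'}(\pi_Zx)dw'$, where $W_{w'}(z)$ is a Schwartz
function of $(w',z)$. Lemma \ref{free} (3) now yields
$\opn{BE(t\pi_b)}\leq Ct^{-n/2}$, and \eqref{BU} follows.
\end{proof}

\section{Separation of bound states}

We prove Theorem \ref{main} by induction on $N$. In Sections 3 to 5 we assume that
it holds for fewer than $N$ particles and that $H^\Gamma$ is of generic type for
all $\Gamma\neq\am$. These assumptions are void when $N=2$.

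Let $0\neq a\neq\am$. Then $e^{-itH^a}$ and $P_a$ are the tensor products of
$e^{-itH^\Gamma}$ and of $P_\Gamma$ over the nontrivial clusters $\Gamma$ of $a$. By
\eqref{gen} no eigenvalue of $H^\Gamma$ is one of its thresholds. Hence $P_a$ is as
in Lemma \ref{channel}. Furthermore, $e^{-itH^a}(1-P_a)$ is a sum of tensor products
in which all factors are bounded from $L^1$ to $L^\infty$ uniformly for $t\geq1$,
and at least one factor has norm $O(t^{-n/2})$. Thus
\begin{equation}\label{sub}
\int_0^\infty|\la f',e^{-itH^a}(1-P_a)f\ra|\,dt<\infty,\qquad
f,f'\in\Sg(X^a),\quad a\neq\am .
\end{equation}
We do not yet know that $H$ has finitely many eigenvalues. \emph{Until Proposition
\ref{repr}, $P_\am$ denotes any projection as in Lemma \ref{channel}, possibly
zero.}

For $c\in\Ag$, let $\Kg_c$ be the subspace of $L^2(X)^\Ag$ consisting of the
vectors $v=(v_a)$ such that $v_a\in\Ran P_a$ and $v_a=0$ unless $a\leq c$. On
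$\Kg_c$ we define $Jv=\sum_av_a$ and the selfadjoint operator
$\HH_0v=(H_av_a)_a$. We define $\Lambda^c=(\Lambda_a^c):L^2(X)\to\Kg_c$ by
downward recursion in $a\leq c$:
\begin{equation}\label{Lam}
\Lambda_a^c=P_a\Big(1-\sum_{a<b\leq c}\Lambda_b^c\Big)
=\sum_{a=a_0<\dots<a_k\leq c}(-1)^kP_{a_0}\cdots P_{a_k},
\end{equation}
where $k\geq0$. Since $P_0=1$, we have $J\Lambda^c=1$. The recursion also shows that
\begin{equation}\label{tri}
\Lambda_a^bP_b=\delta_{ab}P_b .
\end{equation}
Thus $\Theta=1-\Lambda^cJ$ is a bounded projection in $\Kg_c$ with $J\Theta=0$ and
$\Theta\Lambda^c=0$. All these operators preserve the Sobolev space $H^2$. For
$\kappa>0$ we set
\begin{equation}\label{ext}
\HH_c=\Lambda^cH_cJ+\Theta(\HH_0-i\kappa)\Theta .
\end{equation}
The first term is a copy of $H_c$. The second damps the redundant degrees of
freedom.

A \emph{monomial} is a product of factors $P_a$ and $V_\Gamma$, and its \emph{type}
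is the join of the indices of its factors. By \eqref{prod}, a monomial of type $e$
equals $\Op_\Sigma(\varphi)$ with $\varphi\in\Sg(\Sigma)$ and $\Sigma$ of type $e$.

\begin{lemma}\label{system}
{\rm(1)} We have $\HH_c=\HH_0+\sum_{e\leq c}\VV_e$, where the matrices $\VV_e$ do
not depend on $c$. The $(a,b)$ entry of $\VV_e$ is a linear combination of
monomials of type $e$ which begin with $P_a$ and end with $P_b$. It vanishes unless
$b<e$.

\noindent{\rm(2)} If $\kappa$ is large enough, then for all $c$ and $t\geq0$,
\[
e^{-it\HH_c}=\Lambda^ce^{-itH_c}J+e^{-it\HH_c}\Theta,\qquad
\|e^{-it\HH_c}\Theta\|_{\Kg_c\to\Kg_c}\leq Ce^{-t}.
\]
\end{lemma}

\begin{proof}
(1) Let $\mathbb I=H_cJ-J\HH_0$. From $\Lambda^cJ=1-\Theta$ and $\Theta^2=\Theta$
we get
\begin{equation}\label{V}
\HH_c-\HH_0=\Lambda^c\mathbb I+\Theta[\HH_0,\Theta]-i\kappa\Theta .
\end{equation}
The $b$-th entry of $\mathbb I$ is the sum of $V_\Gamma P_b$ over $\Gamma\leq c$
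with $\Gamma\not\leq b$. By \eqref{Lam} and \eqref{tri},
\[
\Theta_{ab}=-\sum(-1)^kP_{a_0}\cdots P_{a_k}P_b,
\]
the sum being over the chains $a=a_0<\dots<a_k\leq c$ with $a_k\not\leq b$. So all
monomials in the $b$-th columns of $\Lambda^c\mathbb I$ and $\Theta$ have type
$>b$. Next, put $a_{k+1}=b$. Since $H_a$ commutes with $P_a$,
\begin{multline*}
H_{a_0}P_{a_0}\cdots P_{a_{k+1}}-P_{a_0}\cdots P_{a_{k+1}}H_{a_{k+1}}\\
=\sum_{j=0}^kP_{a_0}\cdots P_{a_j}(H_{a_j}-H_{a_{j+1}})P_{a_{j+1}}\cdots P_{a_{k+1}} .
\end{multline*}
Each difference on the right is a signed sum of $V_\Gamma$ with $\Gamma\leq a_j$ or
$\Gamma\leq a_{j+1}$, so its insertion does not change the type. Hence the
monomials in the $b$-th column of $\Theta[\HH_0,\Theta]$ also have type $>b$. In
all these formulas $c$ enters only through the requirement that every index be
$\leq c$, that is, that the type be $\leq c$. We obtain $\VV_e$ by collecting the
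monomials of type $e$ in \eqref{V}.

(2) The identity follows from $\HH_c\Lambda^c=\Lambda^cH_c$. Let $\HH_c'$ be
\eqref{ext} with $\kappa=0$. It commutes with $\Theta$ and is a bounded
perturbation of $\HH_0$. Therefore
$e^{-it\HH_c}\Theta=e^{-\kappa t}e^{-it\HH_c'}\Theta$ has norm at most
$Ce^{(C-\kappa)t}$, with $C$ independent of $\kappa$.
\end{proof}

We fix such a $\kappa$. Operators defined on $\Kg_c$ are extended by zero to its
orthogonal complement in $L^2(X)^\Ag$. We write
\[
\VV^c=\sum_{e\leq c}\VV_e,\qquad\GG_c(t)=e^{-it\HH_c},\qquad
\UU(t)=\operatorname{diag}(U_a(t)).
\]
By \eqref{tri}, only the $c$-th component of $\Lambda^cP_c$ can be nonzero. The
$c$-th column of $\VV^c$ vanishes. Hence
\begin{equation}\label{pole}
\VV^c\Lambda^cP_c=0 .
\end{equation}
This identity removes the poles of the resolvent of $H^c$ from the problem.

\section{Born terms}

A \emph{kernel} is a strongly measurable, locally bounded function of $t\geq0$
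whose values are bounded operators in $L^2(X)^\Ag$. Products of kernels are
convolutions, and an operator $B$ independent of $t$ is identified with
$B\delta(t)$. For every kernel $T$, the Neumann series of $(1+T)^{-1}-1$ converges
absolutely in the $L^2$ operator norm, locally uniformly in $t$. Let
\[
K_e=i\VV_e\UU,\qquad L_c=1+\sum_{e\leq c}K_e .
\]
Duhamel's formula and Lemma \ref{system} (2) give
\begin{equation}\label{duh}
L_c^{-1}=1-i\VV^c\GG_c,\qquad e^{-itH_c}=(J\UU L_c^{-1}\Lambda^c)(t).
\end{equation}

\subsection{An algebra of integrable kernels}

We put $\|v\|_\flat=\sum_a\|v_a\|_\flat$ for $v\in L^2(X)^\Ag$. Let $\fA_c$ be the
set of kernels of the form $T(t)=T^c(t)\otimes e^{it\Delta_{X_c}}$, with $T^c(t)$
acting in $L^2(X^c)^\Ag$, such that $\opn{T(t)}\leq\omega(t)$ for some
$\omega\in L^1(0,\infty)$. Let $\|T\|$ be the infimum of $\int\omega\,dt$ over such
$\omega$. Then $\fA_c$ is an algebra, $\|TT'\|\leq\|T\|\|T'\|$, and
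$\fA_b\subset\fA_c$ for $b\leq c$. If $\|T\|<1$, then $(1-T)^{-1}\in1+\fA_c$ and the
Neumann series converges with respect to $\|\cdot\|$.

A \emph{letter} of type $e$ is a function
\[
\Op_\Sigma(\varphi(t))U(t),
\]
where $\Sigma$ is of type $e$ and $\varphi:[0,\infty)\to L^1(\Sigma)$ is measurable,
bounded and of compact support. It is \emph{full} if $\Sigma=X^e\times X^e$. A
\emph{word} is a convolution of letters, and its type is the join of their types.
We let $\fB_c$, $\fI_c$ and $\fJ_c$ be the closures in $\fA_c$ of the spaces of
matrices whose entries are finite sums of, respectively,
\begin{itemize}
\item words of type $\leq c$,
\item words of type $c$,
\item full letters of type $c$.
\end{itemize}
Clearly $\fB_c$ is an algebra, $\fI_c$ is an ideal in it, and
$\fI_b\fI_e\subset\fI_{b\vee e}$.

By $\Pi$ we denote an orthogonal projection of $L^2(X^c)^\Ag$ onto the vectors whose
components are combinations of Hermite functions up to some fixed degree. We use the
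same letter for its tensor product with the identity of $L^2(X_c)$.

\begin{lemma}\label{alg}
{\rm(1)} $K_e\in\fI_e$.

\noindent{\rm(2)} $\fJ_c$ is an ideal in $\fB_c$. Any product of $r=|\Ag|+1$
elements of $\fI_c$ belongs to $\fJ_c$.

\noindent{\rm(3)} If $T\in\fA_c$, then the matrix function $\Pi T^c(t)\Pi$ is
integrable. Conversely, if $k(t)=\Pi k(t)\Pi$ is a locally bounded integrable matrix
function, then $k(t)\otimes e^{it\Delta_{X_c}}\in\fJ_c$.

\noindent{\rm(4)} The $F\in\fJ_c$ which satisfy $F=\Pi F\Pi$ for some $\Pi$ are
dense in $\fJ_c$.
\end{lemma}

\begin{proof}
(1) The entries of $K_e$ are combinations of $BU_b(t)$, where $B$ is a monomial of
type $e>b$. Since
\[
U_b(t)U(-t)=\sum_je^{-it\lambda_j}|\psi_j\ra\la e^{it\Delta}\psi_j|\otimes1,
\]
the restriction of $BU_b(t)$ to $t\leq R$ is a letter of type $e$, by \eqref{prod}.
By \eqref{BU}, the rest has norm $O(R^{1-n/2})$.

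(2) Consider a word with letters $\Op_{\Sigma_j}(\varphi_j(t))U(t)$, $1\leq j\leq k$,
of types $e_j\leq c$. Its value at $t$ is the integral over $t_1+\dots+t_k=t$ of
\[
\Op_{\Sigma_1}(\varphi_1(t_1))U(t_1)\cdots\Op_{\Sigma_k}(\varphi_k(t_k))U(t_k).
\]
Move all the factors $U(t_j)$ to the right by \eqref{weyl}. By \eqref{prod} the
integrand becomes $\Op_\Sigma(\varphi)U(t)$, where
$\|\varphi\|_1\leq\prod\|\varphi_j(t_j)\|_1$ and
\[
\Sigma=\sum_j\{(\xi,y-2s_j\xi):(\xi,y)\in\Sigma_j\}\subset X^c\times X^c,\qquad
s_j=t_1+\dots+t_{j-1}.
\]
The $s_j$ are distinct almost everywhere. If two of the letters have the same type
$e$, then $\Sigma$ contains $(\xi,-2s\xi)$ for all $\xi\in X^e$ and two different
values of $s$. Hence it contains $X^e\times X^e$. It follows that
$\Sigma=X^c\times X^c$ almost everywhere in each of the following cases:
\begin{enumerate}
\item[(i)] one of the letters is full of type $c$;
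\item[(ii)] the join of the types which occur at least twice is $c$.
\end{enumerate}
In these cases $\varphi$ takes values in the separable space $L^1(X^c\times X^c)$,
and its pairing with any $C_0$ function is measurable in the $t_j$. By Pettis'
theorem it is strongly measurable. Integrating, we find that the word is a full
letter of type $c$.

Case (i) shows that $\fJ_c$ is an ideal. Now take a product of $r$ words of type
$c$, and let $e$ be the join of the types which occur in it at least twice. If
$e\neq c$, each of the $r$ words contains a letter of type $\not\leq e$, and that
type occurs only once in the product. This is impossible because $r>|\Ag|$. So we
are in case (ii), and (2) follows by continuity.

(3) Let $h,h'\in\Ran\Pi$ and $\gamma_R(x_c)=e^{-|x_c|^2/R}$. We apply $T(t)$ to
$h\otimes\gamma_1$ and pair the result with $\overline{h'}\otimes\gamma_R$. By
\eqref{compare}, the norms $\|\cdot\|_\sharp$ of the components of the latter are
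bounded uniformly in $R$. Moreover
$\int\gamma_Re^{it\Delta}\gamma_1\,dx_c\to\int\gamma_1dx_c$ as $R\to\infty$. Hence
$|\la h',T^c(t)h\ra|\leq C\omega(t)$. For the converse, note that
$\opn{k(t)\otimes e^{it\Delta_{X_c}}}\leq C|k(t)|$ by Lemma \ref{free} (1), and that
the entries of this kernel become full letters when restricted to $t\leq R$.

(4) Approximate $\varphi$ in $L^1((0,\infty)\times X^c\times X^c)$. We see that a
full letter is a limit of sums of functions
\[
\chi(t)\,|h\ra\la e^{-it\Delta}h'|\otimes e^{it\Delta_{X_c}},
\]
where $h,h'$ are Hermite functions and $\chi$ is bounded with compact support. The
Hermite expansion of $e^{-it\Delta}h'$ converges in $\Sg(X^c)$, locally uniformly in
$t$. Replacing $e^{-it\Delta}h'$ by the partial sums gives the approximation.
\end{proof}

\subsection{Reduction to finite rank}

Let $T_0=1$. For $b\neq0$, let $T_b$ be the sum of the Born terms
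$(-1)^kK_{e_1}\cdots K_{e_k}$ with $e_1\vee\dots\vee e_k=b$. Since $K_0=0$, we have
$L_c^{-1}=\sum_{b\leq c}T_b$.

\begin{proposition}\label{param}
Let $c\neq0$ and $L=L_c$. Suppose that $T_b\in\fI_b$ for $0<b<c$. Then there exist
$\Pi$, $Q,Q'\in1+\fB_c$ and $\Phi,\Psi\in\fB_c$ such that
\begin{equation}\label{QL}
QL=1-\Phi,\qquad LQ'=1-\Psi,\qquad\Phi=\Phi\Pi,\qquad\Psi=\Pi\Psi .
\end{equation}
If moreover $L^{-1}\in1+\fB_c$, then $T_c\in\fI_c$.
\end{proposition}

\begin{proof}
In each term of $T_c$, single out the shortest right segment, or the shortest left
segment, whose indices have join $c$. This gives
\[
T_c=-L^{-1}I=-I'L^{-1},\qquad I=\sum K_eT_b,\qquad I'=\sum T_bK_e,
\]
the sums being over $b<c$ and $e\vee b=c$. By the hypothesis and Lemma \ref{alg}
(1), $I$ and $I'$ belong to $\fI_c$. The last statement of the proposition follows.

Let $S=\sum_{b<c}T_b=L^{-1}-T_c$. Then $S\in1+\fB_c$, $LS=1+I$ and $SL=1+I'$. By
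Lemma \ref{alg} (2) and (4), we may write
\[
(-I')^r=B+F,\qquad(-I)^r=B'+F',
\]
with all terms in $\fJ_c$, where $\|B\|,\|B'\|<1$, $F=\Pi F\Pi$ and $F'=\Pi F'\Pi$.
Then \eqref{QL} holds with
\begin{align*}
Q&=(1-B)^{-1}\sum_{j=0}^{r-1}(-I')^jS,&\Phi&=(1-B)^{-1}F,\\
Q'&=S\sum_{j=0}^{r-1}(-I)^j(1-B')^{-1},&\Psi&=F'(1-B')^{-1}.\qedhere
\end{align*}
\end{proof}

\section{Threshold singularities}

\subsection{The finite dimensional block}

Let $c$ satisfy the hypothesis of Proposition \ref{param}, and let
$m=\Pi L^{-1}\Pi$. By \eqref{QL},
\begin{equation}\label{two}
L^{-1}=Q+\Phi L^{-1}=Q'+L^{-1}\Psi,
\end{equation}
and therefore
\begin{equation}\label{block}
L^{-1}=Q+\Phi Q'+\Phi m\Psi .
\end{equation}
All the kernels here contain the factor $e^{it\Delta_{X_c}}$. We drop it, so that
operators act on functions on $X^c$ and $m$ becomes a finite matrix. By \eqref{duh}
and Lemma \ref{system} (2), $m-\Pi\delta$ is a bounded function of $t$. We write
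$\hat m(z)=\int_0^\infty e^{izt}m(t)dt$ for $z\in\C^+$. By the same two facts and
\eqref{pole},
\begin{equation}\label{mhat}
\hat m(z)=-\Pi\VV^c\Lambda^c(H^c-z)^{-1}(1-P_c)J\Pi+O(1)
\end{equation}
uniformly in $\C^+$. Monomials and their adjoints preserve $\Sg(X^c)$. Thus the
entries of the first term have the form
\begin{equation}\label{entry}
\la f',(H^c-z)^{-1}(1-P_c)f\ra,\qquad f,f'\in\Sg(X^c).
\end{equation}
We call $\lambda\in\R$ \emph{regular} if $\hat m(\lambda+i\eta_j)$ is bounded for
some sequence $\eta_j\downarrow0$.

Each of the two equations \eqref{two} yields a linear equation for $\hat m$, but
its determinant may vanish at a regular point. The following lemma avoids this by
combining the two.

\begin{lemma}\label{wiener}
{\rm(1)} If $\lambda$ is regular, then $\hat m$ extends continuously to a
neighborhood of $\lambda$ in $\overline{\C^+}$.

\noindent{\rm(2)} If every $\lambda\in\R$ is regular, then $L^{-1}\in1+\fB_c$ and
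$T_c\in\fI_c$.
\end{lemma}

\begin{proof}
Let $\ell=\Psi L\Phi$. From \eqref{two} we obtain
\begin{gather*}
k_1:=m\ell=\Pi(1-Q'L)\Phi,\qquad k_2:=\ell m=\Psi(1-LQ)\Pi,\\
k_3:=m-m\ell m=\Pi(Q+Q'-Q'LQ)\Pi .
\end{gather*}
The right sides do not contain $L^{-1}$. By Lemma \ref{alg} (3), the matrix
functions $\ell$, $k_1$, $k_2$ and $k_3-\Pi\delta$ are integrable. Their Laplace
transforms are thus continuous on $\overline{\C^+}$ and vanish at infinity. On
$\Ran\Pi$ and for $z\in\C^+$, we have
\begin{equation}\label{bezout}
(1-\hat k_1)\hat m=\hat k_3,\qquad\hat\ell\hat m=\hat k_2,\qquad
(1-\hat k_1)+\hat m\hat\ell=1 .
\end{equation}
Let $Y=(1-\hat k_1)^*(1-\hat k_1)+\hat\ell^*\hat\ell$. It is continuous on
$\overline{\C^+}$ and tends to $1$ at infinity. The third identity gives
$|v|\leq|(1-\hat k_1)v|+\|\hat m\||\hat\ell v|$. Hence $Y$ is invertible at every
point of $\C^+$ and at every regular point. The first two identities give
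\begin{equation}\label{msol}
\hat m=Y^{-1}\big((1-\hat k_1)^*\hat k_3+\hat\ell^*\hat k_2\big).
\end{equation}
This proves (1).

If all real points are regular, \eqref{msol} shows that the holomorphic function
$\hat m-1$ is continuous on $\overline{\C^+}$ and vanishes at infinity. By Wiener's
theorem applied to $\det Y$, its restriction to $\R$ is the Fourier transform of
some $k\in L^1(\R)$. Holomorphy forces $k$ to vanish for $t<0$, and $k=m-\Pi\delta$
by the uniqueness of the Laplace transform. Now Lemma \ref{alg} (3) and
\eqref{block} give $L^{-1}\in1+\fB_c$. Proposition \ref{param} gives
$T_c\in\fI_c$.
\end{proof}

If $c\neq\am$, the functions \eqref{entry} are bounded in $\C^+$ by \eqref{sub}. So
all real points are regular, and induction on $c$ shows that
\begin{equation}\label{lower}
T_c\in\fI_c\qquad\text{for all }0<c<\am .
\end{equation}
In particular, $c=\am$ satisfies the hypothesis of Proposition \ref{param}.

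\subsection{The full system}

From now on $c=\am$, and we omit the superscript $c$.

\begin{lemma}\label{open}
Take $P_\am=0$ and let $\lambda$ be regular. Then there is a neighborhood $\Omega$
of $\lambda$ in $\C$ such that $\la f',(H-z)^{-1}f\ra$ is bounded in
$\Omega\cap\C^+$ for all $f,f'\in\Sg(X)$. In particular, $H$ has no eigenvalues in
$\Omega$.
\end{lemma}

\begin{proof}
By \eqref{compare} and \eqref{Ub},
$|\la f',U_a(t)v\ra|\leq C\la t\ra^{-n/2}\|v\|_\flat$ for $a\neq\am$. Also
$U_\am=0$. Hence $\la f',(J\UU Tv)(t)\ra$ is integrable for every $T\in\fA_\am$ and
for $T=1$, if $v$ has Schwartz components. The function $\Psi(t)\Lambda f$, which
takes values in $\Ran\Pi$, is integrable as well. Insert \eqref{block} in
\eqref{duh} and take the Laplace transform. We obtain
\[
\la f',(H-z)^{-1}f\ra=\beta_0(z)+\beta_1(z)\hat m(z)\beta_2(z),
\]
where the scalar $\beta_0$, the row $\beta_1$ and the column $\beta_2$ are bounded
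in $\C^+$. It remains to apply Lemma \ref{wiener} (1).
\end{proof}

\begin{proposition}\label{repr}
Let $H$ be of generic type. Then its point spectral subspace is spanned by finitely
many eigenfunctions in $\Sg(X)$. With $P_\am$ the projection onto this subspace,
\eqref{rep} holds with $\opn{\Lambda_a}<\infty$ and $\opn{M_a(s)}\leq\omega(s)$ for
some $\omega\in L^1(0,\infty)$.
\end{proposition}

\begin{proof}
There are finitely many thresholds. Take first $P_\am=0$. By \eqref{gen},
polarization and \eqref{mhat}, each threshold is regular. By Lemma \ref{open} it has
a neighborhood free of eigenvalues. Since $H$ is bounded from below, the first
statement follows from Lemma \ref{known} (1) and (2).

We may therefore repeat the construction with $P_\am$ equal to the projection onto
the whole point spectral subspace. In \eqref{entry}, $(1-P_\am)f$ is then a Schwartz
function orthogonal to all eigenfunctions. Hence \eqref{entry} is bounded for
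$z=\lambda+i\eta$, $0<\eta<1$. This follows from \eqref{gen} if $\lambda$ is a
threshold and from Lemma \ref{known} (3) otherwise. Thus every real point is
regular, and $L^{-1}=1+T$ with $T\in\fA_\am$ by Lemma \ref{wiener} (2). Now
\eqref{duh} is \eqref{rep} with $M_a(s)=(T(s)\Lambda)_a$.
\end{proof}

\section{Completion of the proofs}

\subsection{The upper bound}

Let $G(t)=e^{-itH}P_{\rm ac}$. For $t>0$, let $\mathcal D(t)$ be the least constant
such that $\|G(t)f\|_\infty\leq\mathcal D(t)\|f\|_\flat$. The operator
$V(s)=U(-s)VU(s)$ is an integral of the $\rho(w)$, and $\opn{V(s)}\leq C$ for all
$s$. The Dyson series therefore gives $\opn{U(-t)e^{-itH}}\leq e^{Ct}$. Since
$\opn{P_{\rm ac}}<\infty$, Lemma \ref{free} (2) yields
\begin{equation}\label{short}
\mathcal D(t)\leq Ce^{Ct}t^{-d/2}.
\end{equation}

By \eqref{rep} and \eqref{Ub}, $\opn{G(t)}\leq C$ for all $t\geq0$. As $H$ is real,
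$G(t)$ is its own transpose. So for $u\in L^1\cap L^2$ we have
$|\int uG(t)v\,dx|\leq\|G(t)u\|_\flat\|v\|_\sharp\leq C\|u\|_1\|v\|_\sharp$, that is,
\begin{equation}\label{Gsharp}
\|G(t)v\|_\infty\leq C\|v\|_\sharp .
\end{equation}
Let $t\geq2$. We split \eqref{rep} as $e^{-itH}f=f_1+f_2+f_3$, where $f_1$ is the
term with $a=\am$ and
\begin{align*}
f_2&=\sum_{a\neq\am}\Big(U_a(t)\Lambda_af+\int_0^{t/2}U_a(t-s)M_a(s)f\,ds\Big),\\
f_3&=\sum_{a\neq\am}\int_{t/2}^tU_a(t-s)M_a(s)f\,ds .
\end{align*}
Then $G(t)f_1=0$. By \eqref{Ub} and the definition of $\nu$,
\[
\|f_2\|_\sharp\leq Ct^{-\nu/2}\|f\|_\flat,\qquad
\|f_3\|_\flat\leq\varepsilon(t)\|f\|_\flat,\qquad
\varepsilon(t)=C\int_{t/2}^\infty\omega(s)ds .
\]
Since $G(2t)f=G(t)f_2+G(t)f_3$, \eqref{Gsharp} gives
\[
\mathcal D(2t)\leq Ct^{-\nu/2}+\varepsilon(t)\mathcal D(t).
\]
Choose $t_0\geq2$ such that $\varepsilon(t_0)\leq2^{-1-\nu/2}$. The function
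$\delta(t)=t^{\nu/2}\mathcal D(t)$ satisfies $\delta(2t)\leq C+\delta(t)/2$ for
$t\geq t_0$, and it is bounded on $[1,2t_0]$ by \eqref{short}. Hence it is bounded
on $[1,\infty)$.

Together with \eqref{short} and $\|f\|_\flat\leq\|f\|_1$, this is the upper bound in
\eqref{disp} for $p=\infty$ and $t>0$. Complex conjugation gives the case $t<0$, and
interpolation with the $L^2$ bound gives the other exponents.

\subsection{The lower bound}

Let $a\neq\am$ and $P_a\neq0$. Choose $y\in X_a$ for which different clusters of $a$
are at different positions, and let $\tau_sf(x)=f(x-sy)$. As $s\to\infty$, the
potential $V(x+sy)$ converges boundedly and pointwise to that of $H_a$. Also
$\tau_s^{-1}P_\am\tau_s\to0$ strongly, because $P_\am$ has finite rank. Hence
$\tau_s^{-1}G(t)\tau_s\to e^{-itH_a}$ strongly in $L^2$, and
\[
\|G(t)\|_{L^q\to L^p}\geq\|e^{-itH_a}\|_{L^q\to L^p}.
\]
Apply $e^{-itH_a}$ to $\psi(x^a)e^{-|x_a|^2/|t|}$, where $\psi$ is an eigenfunction
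of $H^a$. We find that the right side is at least
$C^{-1}|t|^{-(\frac12-\frac1p)\dim X_a}$. Taking $a=0$, and then an $a$ with
$\dim X_a=\nu$, we obtain the lower bound in \eqref{disp}. This finishes the
induction on $N$ and the proof of Theorem \ref{main}. \qed

\subsection{Proof of Proposition \ref{typical}}

In both cases the Hamiltonian has the form $H(g)=H(0)+gW$, where $W$ is bounded and
$W\geq w(x)$. In case (2) we have $H^{\{2,3\}}\geq-\Delta$ for $g>0$. This operator
has no eigenvalues, and it satisfies \eqref{gen} because
\[
|\la f,(H^{\{2,3\}}-i\eta)^{-1}f\ra|\leq\la f,(-\Delta)^{-1}f\ra<\infty .
\]
Thus, for the values of $g$ under consideration, the assumptions of Section 3 hold,
and the thresholds and the $P_a$, $a\neq\am$, do not depend on $g$. Take $P_\am=0$
and fix a threshold $\mu$. By Lemma \ref{open} it suffices to show that $\mu$ is
regular for almost every $g$.

The operator $\VV\Lambda=\Lambda H(g)-\HH_0\Lambda$ is affine in $g$. By
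\eqref{mhat}, the entries of $\hat m(z)$ are therefore, up to bounded terms,
combinations of finitely many functions $\la f',(H(g)-z)^{-1}f\ra$. Here $f$ and
$f'$ belong to a countable set which is independent of $g$, and whose elements are
obtained from Hermite functions by applying bounded potentials and the $P_a$. The
eigenfunctions decay exponentially and
$\la x\ra^{1/2}\leq\la x'\ra^{1/2}+|x-x'|^{1/2}$, so each $P_a$ preserves
$w^{1/2}L^2$. Hence the elements of this set lie in $W^{1/2}L^2$. By polarization,
there is a sequence of nonzero $f_j\in W^{1/2}L^2$ such that $\mu$ is regular for
$H(g)$ as soon as all the functions
\[
\phi_j(g,z)=\la f_j,(H(g)-z)^{-1}f_j\ra
\]
are bounded along a common sequence $z=\mu+i\eta$, $\eta\downarrow0$.

Fix $z\in\C^+$. As a function of $g$, $\phi_j$ is bounded and continuous for
$\operatorname{Im}g\leq0$ and holomorphic for $\operatorname{Im}g<0$. With
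$u=(H(g)-z)^{-1}f_j$,
\[
\operatorname{Im}\phi_j=|\operatorname{Im}g|\,\|W^{1/2}u\|_2^2
+\operatorname{Im}z\,\|u\|_2^2>0 .
\]
Let $\gamma_j=\|W^{-1/2}f_j\|_2$. Since $|\phi_j|\leq\gamma_j\|W^{1/2}u\|_2$, it
follows that $|\phi_j(-i,z)|\leq\gamma_j^2$. The harmonic function
$\operatorname{Re}(e^{-i\pi/4}\phi_j^{1/2})$ lies between $|\phi_j/2|^{1/2}$ and
$|\phi_j|^{1/2}$. Poisson's formula at $g=-i$ therefore gives
\[
\int_\R\sum_{j\geq1}2^{-j}\gamma_j^{-1}|\phi_j(g,z)|^{1/2}\frac{dg}{\pi(1+g^2)}
\leq\sqrt2,\qquad z\in\C^+ .
\]
Put $z=\mu+i/k$. By Fatou's lemma, the sum has a finite lower limit as $k\to\infty$
for almost every $g$. For such $g$ all the $\phi_j$ are bounded along one
subsequence, and $\mu$ is regular. \qed

\end{document}
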